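# Decay of correlation functions for chains of anharmonic oscillators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the deterministic evolution of an anharmonic chain with short range interactions, started from the Gibbs measure at fixed temperature and pressure. For potentials that are homogeneous of degree $d>2$, we prove that the correlation of the momentum, or of the stress, with any polynomial observable is $O(t^{-1/2}(\log t)^{d+2})$, uniformly in space. The class contains the purely quartic Fermi–Pasta–Ulam–Tsingou (FPUT) chain, the Hertzian chain, and arbitrarily weak perturbations of every short range harmonic chain. In these chains the Airy and Pearcey peaks of the harmonic momentum correlation therefore do not survive. For the quartic chain at zero pressure, $1/2$ is the exponent predicted by fluctuating hydrodynamics. We also show that the spectral measures are smooth away from zero frequency, so that all correlation functions converge as $t\to\infty$. Finally, for every nearest neighbour FPUT potential, we obtain the rate $t^{-1/2}$, up to logarithms, for mass, momentum and energy correlations in the laboratory frame. No ergodicity is assumed.

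## 1. Introduction

The subject of this paper is the long time behaviour, in thermal equilibrium, of the chain with Hamiltonian

$$
H=\sum_{j}\frac{p_j^2}{2}+\sum_{s=1}^m\sum_j V_s(q_{j+s}-q_j). \tag{1.1}
$$

We use the stretches $r_j=q_{j+1}-q_j$ as variables, so that $q_{j+s}-q_j=r_j+\dots+r_{j+s-1}$, and let $j$ run over $\mathbb Z/N\mathbb Z$. In terms of the stress $\sigma_j=\partial H/\partial r_j$, the equations of motion are

$$
\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=\sigma_j-\sigma_{j-1}. \tag{1.2}
$$

They conserve $H$ and $R=\sum_j r_j$. Hence they preserve the Gibbs measure at inverse temperature $\beta>0$ and pressure $P$,

$$
d\mu_N=Z_N^{-1}e^{-\beta(H+PR)}\,dr\,dp, \tag{1.3}
$$

whose averages we write as $\langle\cdot\rangle_N$. Throughout we assume that, for some $d>2$,

$$
V_s\in C^2,\qquad V_s\ge0,\qquad |V_s''(x)|\le C(1+|x|)^{d-2},\qquad V_1(x)+Px\ge c|x|-C. \tag{1.4}
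$$

For an observable $f$, let $f_j(t)$ be its translate by $j$ sites, evaluated at time $t$. The correlation functions are

$$
C^N_{fg}(j,t)=\langle f_j(t)g_0\rangle_N-\langle f\rangle_N\langle g\rangle_N,\qquad C_{fg}(j,t)=\lim_{N\to\infty}C^N_{fg}(j,t). \tag{1.5}
$$

When $f$ and $g$ are taken from the stretch $r$, the momentum $p$ and the energy density $e$, numbered in this order, we write $S_{\alpha\alpha'}(j,t)$ with $\alpha,\alpha'=1,2,3$.

For harmonic potentials these functions can be computed [14]. Grava, Kriecherbauer, Mazzuca and McLaughlin [8] determined their asymptotics for interactions of finite range. The momentum correlation has two Airy peaks of height $t^{-1/3}$ and, for special spring constants, Pearcey peaks of height $t^{-1/4}$. In their simulations both kinds of peak appear to persist under a weak nonlinearity, over the times that could be reached.

For anharmonic chains the expected picture comes from nonlinear fluctuating hydrodynamics [2, 17]. Generically the sound peaks should have height $t^{-2/3}$ and a Kardar–Parisi–Zhang (KPZ) profile. For an even potential at zero pressure they should be diffusive, of height $t^{-1/2}$ up to possible logarithms [17, Sec. 4].

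Much less has been proved. Aggarwal and Nicoletti [1] established ballistic scaling, in the sense of distributions, for the integrable Toda lattice in a range of parameters. Lukkarinen and Spohn [12] proved decay on the kinetic time scale for a weakly nonlinear lattice Schrödinger equation in dimension at least four. For the FPUT chain at low temperature there are lower bounds on relaxation times [9]. For general quantum spin chains, Doyon [4] proved that time averages of correlations vanish along almost every ray, without a rate. Outside the integrable cases, we know of no published proof that the momentum correlation of a chain (1.1) tends to zero.

Our main result is such a proof, with a power law, for the homogeneous potentials

$$
V_s(x)=\frac{\kappa_s^{\pm}}{d}\,|x|^d\quad\text{for }\pm x\ge0,\qquad \kappa^\pm_s\ge0,\quad d>2. \tag{1.6}
$$

At every temperature, and every pressure allowed by (1.4), we show that

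$$
\sup_{j\in\mathbb Z}|S_{2\alpha}(j,t)|\le C\,\frac{(\log t)^{d+2}}{\sqrt t},\qquad \alpha=1,2,3, \tag{1.7}
$$

and that the stress obeys the same bound (Theorem 2.8). This is faster than both harmonic rates. After a shift of the stretch, (1.6) includes arbitrarily weak polynomial perturbations of every chain studied in [8] (Example 2.10). It also includes the quartic chain at zero pressure, so the exponent in (1.7) cannot be improved in general if the prediction of [17] is correct.

For the same potentials we prove that the dynamical structure factors are $C^\infty$ at every non-zero frequency (Theorem 2.7). Thus there are no sharp phonon lines, and the correlation functions converge without time averaging. For nearest neighbour chains with any potential satisfying (1.4), we prove a bound of the form (1.7) for all three conserved densities, measured at a fixed position in space (Theorem 3.1).

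The mechanism is as follows. Up to time $t$, a correlation function cannot distinguish the infinite chain from a ring of slightly more than $t$ particles. On this ring the energy has relative fluctuations of order $t^{-1/2}$. For a homogeneous potential, rescaling the amplitude of a solution only changes the rate of its clock, so at time $t$ the clock is uncertain by about $\sqrt t$. This averages out all frequencies much larger than $t^{-1/2}$. The remaining frequencies carry little weight in the momentum and the stress, because these are currents of conserved fields.

Some ingredients are known. Kozlov and Treshchev [10] used scaling to prove weak convergence of densities for quasi-homogeneous systems with finitely many degrees of freedom. Bounds on the speed of propagation go back to [3, 11, 13]. Prosen [15] and Doyon [5] used fluctuations of conserved quantities inside the light cone to bound diffusion constants from below. The new step is to combine the exact symmetry with the light cone, in quantitative form, to obtain pointwise decay in infinite volume.

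We do not prove KPZ scaling, nor a lower bound on the height of the peaks. We show that $S_{11}$ and $S_{33}$ converge, but not that their limits vanish. For non-homogeneous potentials, decay in the particle label $j$ remains open.

Section 2 treats homogeneous potentials and Section 3 the laboratory frame. Two standard estimates, on the Gibbs measure and on propagation, are proved in the appendices.

## 2. The homogeneous oscillator with short range interactions

The constants $c,C,t_0$ may depend on the potentials, on $\beta$ and $P$, and on the observables. They never depend on $N,j,k,t$ or $n$. We write $O(\ell^{-\infty})$ for a quantity bounded by $C_A\ell^{-A}$ for every $A$, and $\|\cdot\|_q$ for the norm of $L^q(\mu_N)$. Assumption (1.6) is not used before Lemma 2.5.

**Definition 2.1.** A *local observable* is a real $C^1$ function of finitely many variables $r_j,p_j$ whose gradient grows at most polynomially. It is *homogeneous of degree* $b$ if $f(e^zr,e^{dz/2}p)=e^{bz}f(r,p)$ for all $z\in\mathbb R$. We denote by $\mathcal A$ the linear span of the homogeneous local observables.

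The space $\mathcal A$ contains all polynomials. Under (1.6) it also contains the stress, the energy density and the energy current.

**Proposition 2.2.** *Put $W=H+\sum_j|r_j|$. For all large $N$ the following hold.*

*a) $\langle e^{c|r_0|}\rangle_N\le C$, and $\langle e^{\varepsilon W}\rangle_N\le e^{C\varepsilon N}$ for $0\le\varepsilon\le c$.*

*b) For $N'\ge N$, the laws under $\mu_N$ and $\mu_{N'}$ of the variables in an interval of at most $N/2$ sites differ by at most $Ce^{-cN}$ in total variation.*

*c) The joint law of the variables in two intervals at distance $\ell$ differs from the product of its marginals by at most $Ce^{-c\ell}$ in total variation.*

The proof is in Appendix A.

We also need the *partial dynamics*, in which the particles with $|j|\le\ell$ move and all others are held fixed:

$$
\dot r_j=\mathbf 1_{|j+1|\le\ell}\,p_{j+1}-\mathbf 1_{|j|\le\ell}\,p_j,\qquad \dot p_j=\mathbf 1_{|j|\le \ell}\,(\sigma_j-\sigma_{j-1}).
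$$

This vector field is divergence free and conserves $H$ and $R$, so it preserves $\mu_N$. Let $f^\ell_0(t)$ be the corresponding evolution of $f$, and $f_j^\ell(t)$ its translate. For large $\ell$, the latter depends only on the sites within distance $\ell+m$ of $j$, and it is the same function on all sufficiently large rings. Set

$$
\ell(t)=\lceil t(\log t)^{2d}\rceil,\qquad N(t)=16\,\ell(t).
$$

**Proposition 2.3.** *Let $f$ be a local observable and $t\ge t_0$. Uniformly in $|t'|\le 2t$, $\ell\ge\ell(t)$ and $N\ge4\ell$,*

$$
\|f_0(t')-f_0^\ell(t')\|_4=O(\ell^{-\infty}).
$$

The proof is in Appendix B.

**Lemma 2.4.** *For local observables the limit (1.5) exists, locally uniformly in time. For $t\ge t_0$ and $|t'|\le2t$,*

$$
C_{fg}(j,t')=\begin{cases}C^{N(t)}_{fg}(j,t')+O(t^{-\infty}),&|j|\le4\ell(t),\\[2pt] O(|j|^{-\infty}),&|j|>4\ell(t).\end{cases} \tag{2.1}
$$

*Proof.* Let $\ell\ge\ell(t)$ and $|j|\le4\ell$. The function $f_j^\ell(t')g_0$ depends on an interval of at most $8\ell$ sites, and it is bounded in $L^2$ by stationarity. Propositions 2.2 b) and 2.3 and the Cauchy–Schwarz inequality give

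$$
C^N_{fg}(j,t')-C^{N'}_{fg}(j,t')=O(\ell^{-\infty})\qquad\text{for all }N,N'\ge16\ell .
$$

This proves the existence of the limit and the first line of (2.1).

For the second line take $\ell=\lfloor |j|/4\rfloor$. Then $f_j^\ell(t')$ and $g_0$ depend on intervals at distance at least $|j|/2$, and Proposition 2.2 c) applies. ∎

By Lemma 2.4 the spatial Fourier transform below is continuous in $(k,t)$. It is a positive definite kernel in $(f,t)$, so Bochner's theorem gives

$$
\widehat C_{fg}(k,t):=\sum_{j\in\mathbb Z}e^{ikj}C_{fg}(j,t)=\int e^{i\omega t}\,\nu_k^{fg}(d\omega),\qquad |k|\le\pi. \tag{2.2}
$$

The measures $\nu_k^{fg}$ are the dynamical structure factors. They form a positive semidefinite matrix in $(f,g)$, and $\nu_k^{gg}(\mathbb R)=\widehat C_{gg}(k,0)\le C$.

By (1.2) and stationarity, $\partial_t^2C^N_{rr}$ is the lattice Laplacian of $C^N_{pp}$, and $\partial_t^2C^N_{pp}$ is the lattice Laplacian of $C^N_{\sigma\sigma}$. Both identities pass to the limit $N\to\infty$ in the sense of distributions. Therefore

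$$
\omega^2\,\nu_k^{rr}=4\sin^2(k/2)\,\nu_k^{pp},\qquad \omega^2\,\nu_k^{pp}=4\sin^2(k/2)\,\nu_k^{\sigma\sigma}. \tag{2.3}
$$

### Correlation decay

For the rest of this section we assume (1.6). The next lemma shows that, at time $t$, the correlation functions of the ring vary only on the time scale $t/\sqrt N$.

**Lemma 2.5.** *Let $f,g\in\mathcal A$. For all large $N$, all $j$, all $t>0$ and all integers $1\le n\le cN$,*

$$
\big|\partial_t^{2n}C^N_{fg}(j,t)\big|\le C\left(\frac{CnN}{t^2}\right)^{n}. \tag{2.4}
$$

*Proof.* By linearity we may take $f$ and $g$ homogeneous. Let $b$ be the sum of their degrees, and put $G(t)=\langle f_j(t)g_0\rangle_N$.

Define $\Psi_z(r,p)=(e^zr,e^{dz/2}p)$ and $a=d/2-1>0$. The stress is homogeneous of degree $d-1$, so the flow $\Phi_t$ of (1.2) satisfies

$$
\Phi_t\circ\Psi_z=\Psi_z\circ\Phi_{e^{az}t}.
$$

Change variables by $\Psi_z$ in the integral that defines $G(e^{-az}t)$. For real $z$ this gives

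$$
G(e^{-az}t)=e^{bz}\,\langle f_j(t)\,g_0\,\rho_z\rangle_N, \tag{2.5}
$$

where

$$
\rho_z=\exp\Big[N\big(1+\tfrac d2\big)z-\beta(e^{dz}-1)H-\beta P(e^z-1)R\Big].
$$

The case $f=g=1$ shows that $\langle\rho_z\rangle_N=1$ for real $z$.

Now let $z=x+iy$ be complex and small. The exponent of $\rho_z$ equals $zY+O(|z|^2W)$, with the real function $Y=N(1+d/2)-\beta dH-\beta PR$. Comparing the exponents at $z$ and at $4x$, we find

$$
|\rho_z|^2\le\rho_{4x}^{1/2}\,e^{C|z|^2W}.
$$

The Cauchy–Schwarz inequality and Proposition 2.2 a) then yield

$$
\|\rho_z\|_2^2\le\langle\rho_{4x}\rangle_N^{1/2}\,\big\langle e^{2C|z|^2W}\big\rangle_N^{1/2}\le e^{C'N|z|^2},\qquad |z|\le c. \tag{2.6}
$$

By stationarity, $\|f_j(t)g_0\|_2\le\|f\|_4\|g\|_4\le C$. Hence the right hand side of (2.5) is holomorphic for $|z|<c$ and bounded by $Ce^{CN|z|^2}$.

Since $a\neq0$, we can use $t'=e^{-az}t$ as the variable. Thus $G$ extends holomorphically to a disc $|t'-t|\le ct$, where

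$$
|G(t')|\le C\exp\big(CN|t'-t|^2/t^2\big).
$$

Cauchy's estimate on the circle of radius $t\sqrt{n/N}$ gives

$$
|G^{(2n)}(t)|\le C\,(2n)!\,\Big(\frac{N}{nt^2}\Big)^ne^{Cn},
$$

and (2.4) follows. ∎

For the harmonic chain $a=0$, and (2.5) carries no information about the dependence on time.

Lemma 2.4 compares the ring with the infinite chain only through values, not derivatives. We therefore replace derivatives by the averaging operator

$$
A_hF(t)=\frac1h\int_{-h}^h\Big(1-\frac{|s|}h\Big)F(t+s)\,ds .
$$

It multiplies $e^{i\omega t}$ by $\operatorname{sinc}^2(h\omega/2)\in[0,1]$, where $\operatorname{sinc}x=\sin x/x$.

**Lemma 2.6.** *Let $f,g\in\mathcal A$. There is $C_1$ such that, for $t\ge t_0$, $1\le n\le t$ and $0<h\le t/(2n)$,*

$$
\sum_{j\in\mathbb Z}\big|(1-A_h)^nC_{fg}(j,\cdot)(t)\big|\le CN(t)\left(\frac{C_1nh^2N(t)}{t^2}\right)^n+2^n\,O(t^{-\infty}). \tag{2.7}
$$

*Proof.* By Taylor's formula, $(1-A_h)F$ is the convolution of $F''$ with a kernel supported in $[-h,h]$ and of $L^1$ norm at most $h^2$. Hence $|(1-A_h)^nF(t)|$ is bounded by each of

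$$
h^{2n}\sup_{[t/2,\,3t/2]}|F^{(2n)}|\qquad\text{and}\qquad 2^n\sup_{[t/2,\,3t/2]}|F|.
$$

Insert (2.1). For the fewer than $N(t)$ terms $C_{fg}^{N(t)}(j,\cdot)$, use the first bound and Lemma 2.5. For the error terms, use the second bound and sum over $j$. ∎

We can now prove the two main theorems.

**Theorem 2.7.** *Assume (1.4) and (1.6), and let $f,g\in\mathcal A$.*

*a) For every $k$, the measure $\nu_k^{fg}$ has a $C^\infty$ density on $\mathbb R\setminus\{0\}$.*

*b) As $t\to\infty$, we have $\widehat C_{fg}(k,t)\to\nu_k^{fg}(\{0\})$ for every $k$, and $C_{fg}(j,t)$ converges uniformly in $j$.*

*Proof.* Take $h=1$ and fix $n\ge4$. By (2.7),

$$
(1-A_1)^n\widehat C_{fg}(k,\cdot)(t)=O(t^{2-n})\qquad\text{as }t\to+\infty .
$$

The same holds as $t\to-\infty$, because $C_{fg}(j,-t)=C_{gf}(-j,t)$.

This function of $t$ is the Fourier transform of the measure $(1-\operatorname{sinc}^2(\omega/2))^n\,\nu_k^{fg}$, which therefore has a density of class $C^{n-4}$. The factor in front of $\nu_k^{fg}$ is smooth and positive for $\omega\ne0$, and $n$ is arbitrary. This proves a).

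Statement b) follows from the Riemann–Lebesgue lemma and dominated convergence in $k$. ∎

Take $k=0$ and let $f=g$ be the energy current. The theorem then says that the Green–Kubo integrand converges to the Drude weight, and that the frequency dependent thermal conductivity is finite and smooth for $\omega\ne0$.

Polynomials are dense in $L^2$ of the Gibbs measure. So the theorem also says that the Liouville operator of the infinite chain has purely absolutely continuous spectrum on the orthogonal complement of the invariant functions. In particular, for these chains ergodicity is equivalent to mixing.

**Theorem 2.8.** *Assume (1.4) and (1.6). Let $f$ be the momentum $p$ or the stress $\sigma$, and let $t\ge t_0$.*

*a) For every $g\in\mathcal A$,*

$$
\sup_{j}|C_{fg}(j,t)|\le C\,t^{-1/2}(\log t)^{d+2}.
$$

*b) If $g$ is also $p$ or $\sigma$, then for $0<|k|\le\pi$,*

$$
|\widehat C_{fg}(k,t)|\le C\,\frac{(\log t)^{2d+2}}{k^2t},\qquad \sup_j|C_{fg}(j+1,t)-C_{fg}(j,t)|\le C\,\frac{(\log t)^{2d+3}}{t}.
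$$

*Proof.* Choose

$$
n=\lceil3\log t\rceil,\qquad h=\frac{t}{\sqrt{e\,C_1nN(t)}} .
$$

These values are admissible in Lemma 2.6 for large $t$. The right hand side of (2.7) is then at most $CN(t)t^{-3}+O(t^{-\infty})=O(t^{-1})$. By (2.2), uniformly in $k$,

$$
\widehat C_{fg}(k,t)=\int e^{i\omega t}M(\omega)\,\nu^{fg}_k(d\omega)+O(t^{-1}),\qquad M(\omega)=1-\big(1-\operatorname{sinc}^2(h\omega/2)\big)^n. \tag{2.8}
$$

Since $1-(1-u)^n\le nu$ for $u\in[0,1]$, the multiplier satisfies

$$
0\le M(\omega)\le\min\Big(1,\frac{\lambda^2}{\omega^2}\Big),\qquad \lambda=\frac{2\sqrt n}{h}\asymp t^{-1/2}(\log t)^{d+1}.
$$

In particular $\omega^2M(\omega)\le\lambda^2$. For $f\in\{p,\sigma\}$, the identities (2.3) now give

$$
\int M\,d\nu_k^{ff}\le C\min\Big(1,\frac{\lambda^2}{k^2}\Big). \tag{2.9}
$$

For any $g\in\mathcal A$ we have $\int M\,d\nu_k^{gg}\le C$.

By the Cauchy–Schwarz inequality, the integral in (2.8) is bounded by

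$$
\Big(\int M\,d\nu_k^{ff}\Big)^{1/2}\Big(\int M\,d\nu_k^{gg}\Big)^{1/2}.
$$

In case a) this is at most $C\min(1,\lambda/|k|)$. Inverting the Fourier transform, we obtain

$$
\sup_j|C_{fg}(j,t)|\le C\int_{-\pi}^\pi\min\Big(1,\frac\lambda{|k|}\Big)dk+\frac Ct\le C\lambda\log\frac1\lambda,
$$

which proves a).

In case b), (2.9) applies to both factors, so

$$
|\widehat C_{fg}(k,t)|\le C\min(1,\lambda^2/k^2)+C/t.
$$

This is the first bound. Multiplying by $|e^{-ik}-1|\le|k|$ and integrating over $k$ gives $C\lambda^2\log(1/\lambda)$, which is the second. ∎

Statement b) also rules out the oscillations of amplitude $t^{-1/2}$, on the scale of the lattice, that fill the sound cone of a harmonic chain.

**Example 2.9.** The purely quartic chain, with $m=1$ and $V_1(x)=x^4/4$, satisfies the hypotheses for all $\beta$ and $P$. Thus

$$
\sup_j|S_{22}(j,t)|\le Ct^{-1/2}(\log t)^6.
$$

The Hertzian chain of elastic beads, with $V_1(x)=\frac25\max(-x,0)^{5/2}$, satisfies them for all $\beta$ and all $P>0$.

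**Example 2.10.** Let $\kappa_1>0$ and $\kappa_2,\dots,\kappa_m\ge0$ be arbitrary spring constants. For $\chi\ne0$ put

$$
V_s(y)=\kappa_s\Big(\frac{y^2}2+\frac{\chi}{3s}\,y^3+\frac{\chi^2}{12s^2}\,y^4\Big).
$$

This differs from $\frac{\kappa_s\chi^2}{12s^2}(y+s/\chi)^4$ by an affine function. In the variables $r_j+1/\chi$ the chain therefore has the form (1.6), with $d=4$ and a shifted pressure. For $m=1$ it is an FPUT chain with cubic and quartic terms.

For $\chi=0$ the function $S_{22}$ has Airy peaks of height $t^{-1/3}$. If moreover $m=2$, $\kappa_1=1$ and $\kappa_2=1/4$, it has a Pearcey peak of height $t^{-1/4}$ [8]. For every $\chi\ne0$, however small, (1.7) holds and both kinds of peak eventually disappear. The constant in (1.7) is not uniform as $\chi\to0$, so the peaks may still be visible in simulations over a finite time.

## 3. General potentials and correlations in the laboratory frame

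In this section $m=1$, and $V_1$ is any potential satisfying (1.4). Up to an additive constant, this includes every FPUT potential $x^2/2+\chi x^3/3+\gamma x^4/4$ with $\gamma>0$. The Gibbs measure is now a product measure. Galilean invariance will take the place of scaling.

As in [8], give the chain a rest spacing $\Delta$. We choose it so that the mean spacing $\bar\Delta=\Delta+\langle r_0\rangle$ is positive. The physical position of particle $j$, measured from the initial position of particle $0$, is

$$
Q_j(t)=\sum_{i=0}^{j-1}\big(r_i(0)+\Delta\big)+\int_0^tp_j(s)\,ds,
$$

with the usual convention for $j\le0$.

To a local observable $f$ we associate the density $\sum_jf_j(t)\,\delta(x-Q_j(t))$. The choices $f=1,p,e$ give the densities of mass, momentum and energy. Up to the factor $1/\bar\Delta$, the spatial Fourier transform of the connected correlation of two such densities is the intermediate scattering function

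$$
I_{fg}(k,t)=\sum_{j\in\mathbb Z}\ \lim_{N\to\infty}\big\langle f_j(t)\,g_0\,e^{ikQ_j(t)}\big\rangle_N,\qquad k\in\mathbb R\setminus\{0\}. \tag{3.1}
$$

**Theorem 3.1.** *Let $m=1$, assume (1.4), and let $f,g$ be local observables that are polynomials in the momenta.*

*a) The series (3.1) converges absolutely, and $|I_{fg}(k,t)|\le C$ for all $k\ne0$ and all $t$.*

*b) Uniformly for $|k|\ge t^{-1/2}(\log t)^{d+1}$, we have $I_{fg}(k,t)=(1+|k|)\,O(t^{-\infty})$.*

*c) For every Schwartz function $\phi$ and all $t\ge t_0$,*

$$
\sup_{x\in\mathbb R}\Big|\int e^{-ikx}\,\widehat\phi(k)\,I_{fg}(k,t)\,dk\Big|\le C_\phi\,t^{-1/2}(\log t)^{d+1}.
$$

The integral in c) is the correlation function in physical space, smoothed with $\phi$.

*Proof.* Denote the $j$-th term of (3.1) by $I(j,k,t)$, and put $\varphi(k)=\langle e^{ik(r_0+\Delta)}\rangle$. Since $r_0$ has a density, $|\varphi(k)|\le e^{-c\min(k^2,1)}$.

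Let $t\ge t_0$ and $\ell\ge\ell(t)$. By Proposition 2.3, we may replace $f_j(t)$ and $\int_0^tp_j$ by their versions for the partial dynamics centred at $j$, at the cost of an error $(1+|k|)O(\ell^{-\infty})$. As the measure is a product, the limit in (3.1) exists. Moreover, for $|j|\le4\ell(t)$ it equals the value at $N=N(t)$ up to $(1+|k|)O(t^{-\infty})$.

For $|j|>4\ell(t)$ take $\ell=\lfloor|j|/4\rfloor$. After the replacement, at least $|j|/2$ of the spacings in $Q_j$ are independent of everything else in the average. Hence

$$
|I(j,k,t)|\le Ce^{-c\min(k^2,1)|j|}+(1+|k|)\,O(|j|^{-\infty}). \tag{3.2}
$$

The same bound holds at all times of modulus at most $2t$. This proves absolute convergence.

To complete a), apply the Cauchy–Schwarz inequality to the sums

$$
L^{-1/2}\sum_{j=1}^Lf_j(t)e^{ikQ_j(t)}\qquad\text{and}\qquad L^{-1/2}\sum_{j=1}^Lg_je^{ikQ_j(0)}.
$$

The modulus of the first sum involves only differences of positions at time $t$, so its law does not depend on $t$. Letting $N\to\infty$ and then $L\to\infty$, we get

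$$
|I_{fg}(k,t)|^2\le I_{ff}(k,0)\,I_{gg}(k,0).
$$

Suppose that $f$ depends on the sites in $[-n,n]$. For $j>2n$, independence shows that the $j$-th term of $I_{ff}(k,0)$ is $B(k)\varphi(k)^{j-2n-1}$, where $B$ is bounded and $B(k)=\langle f\rangle^2+O(k)$. The term with index $-j$ is its complex conjugate. Therefore

$$
I_{ff}(k,0)=2\operatorname{Re}\frac{B(k)}{1-\varphi(k)}+O(1).
$$

This is bounded away from $k=0$. Near $k=0$ we have $1-\varphi(k)=-ik\bar\Delta+O(k^2)$, so the singular part of the quotient is purely imaginary. This proves a).

We turn to b). For the stated values of $k$, (3.2) shows that the terms with $|j|>4\ell(t)$ sum to $(1+|k|)O(t^{-\infty})$.

For the other terms we work on the ring with $N=N(t)$. The mean momentum $\bar p=N^{-1}\sum_ip_i$ is conserved. It is a centred Gaussian variable of variance $1/(\beta N)$, independent of the relative variables $(r_i,\,p_i-\bar p)_i$. These evolve autonomously, and $Q_j(t)-\bar p\,t$ is a function of them.

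The product $f_j(t)g_0$ is a polynomial in $\bar p$ of fixed degree. Its coefficients are functions of the relative variables and are bounded in $L^1$ by stationarity. For each fixed power $l$,

$$
\big|\langle\bar p^{\,l}e^{ikt\bar p}\rangle_N\big|\le C_l\exp\Big(-\frac{k^2t^2}{4\beta N}\Big)\le C_l\,e^{-c(\log t)^2}.
$$

Summing over the fewer than $N(t)$ values of $j$ proves b).

Finally, c) follows by using a) for $|k|<t^{-1/2}(\log t)^{d+1}$ and b) for the remaining $k$. ∎

Theorem 3.1 reflects the wandering of the chain relative to the laboratory. This effect is already present in the harmonic case, where it is classical [6]. Theorem 2.8, in contrast, follows the particles, and the decay it describes is caused by the anharmonicity.

## Appendix A. Proof of Proposition 2.2

For small $c$, (1.4) gives $\int e^{cW}e^{-\beta(H+PR)}\,dr\,dp\le e^{CN}$. Restricting the integral for $Z_N$ to $|r_j|,|p_j|\le1$ gives $Z_N\ge e^{-CN}$. Hence $\langle e^{cW}\rangle_N\le e^{CN}$, and Jensen's inequality yields the second bound in a).

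The momenta are independent Gaussian variables, so the remaining claims concern only the stretches. Adding $V_2=0$ if necessary, we may assume $m\ge2$. Put

$$
w(r_0,\dots,r_{m-1})=\exp\Big[-\frac\beta m\sum_{i=0}^{m-1}\big(V_1(r_i)+Pr_i\big)-\beta\sum_{s=2}^mV_s(r_0+\dots+r_{s-1})\Big].
$$

Then $0<w\le Ce^{-c\sum_i|r_i|}$. The transfer operator

$$
(TF)(r_0,\dots,r_{m-2})=\int w(r_0,\dots,r_{m-1})\,F(r_1,\dots,r_{m-1})\,dr_{m-1}
$$

is bounded on $L^2(\mathbb R^{m-1})$. Its power $T^{m-1}$ has a strictly positive kernel bounded by $C\eta(\mathbf x)\eta(\mathbf y)$, where $\eta(\mathbf x)=e^{-c|\mathbf x|}$.

We use Jentzsch's theorem [16, Thm V.6.6]: the spectral radius of a Hilbert–Schmidt operator with strictly positive kernel is a simple eigenvalue, it has positive right and left eigenfunctions $\psi,\psi^*$, and all other eigenvalues have smaller modulus. Apply it to $T^{m-1}$, and multiply $w$ by a constant so that this eigenvalue is $1$. By simplicity and positivity, $T$ fixes $\psi$ and its adjoint fixes $\psi^*$.

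Normalize $\int\psi\psi^*=1$. Then $\|T^n-\psi\otimes\psi^*\|\le C\theta^n$ for some $\theta<1$. Splitting off a factor $T^{m-1}$ on each side, we obtain for $n\ge2m-2$

$$
T^n(\mathbf x,\mathbf y)=\psi(\mathbf x)\psi^*(\mathbf y)+O(\theta^n)\,\eta(\mathbf x)\eta(\mathbf y),\qquad \psi,\psi^*\le C\eta. \tag{A.1}
$$

In particular, the partition function of the stretches is $\int T^N(\mathbf x,\mathbf x)\,d\mathbf x=1+O(\theta^N)$. The density of $(r_0,\dots,r_{m-2})$ is therefore at most $C\eta^2$, which completes a).

Up to this normalization, the density of the stretches in one or two intervals is a product. It contains the factors $w$ inside the intervals and one kernel $T^n$ for each complementary arc, where $n$ is the length of the arc up to a constant. Replace each such kernel by $\psi\otimes\psi^*$. By (A.1) and the bound $\sup_l\|T^l\|<\infty$, this changes the density by $O(\theta^n)$ in $L^1$.

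For one interval the resulting density does not depend on $N$, which gives b). For two intervals it is the product of the corresponding one-interval densities, which gives c). ∎

## Appendix B. Proof of Proposition 2.3

Put $\Lambda=(\log\ell)^2$. Let $\mathcal G$ be the event on which, for all $|j|\le\ell+m$,

- $|p_j(0)|\le\Lambda$, and
- $|r_j(s)|\le\Lambda$ for all $|s|\le2t$, along both the full and the partial dynamics.

For either dynamics,

$$
\sup_{s\in[i,i+1]}|r_j(s)|\le|r_j(i)|+\int_i^{i+1}\big(|p_j|+|p_{j+1}|\big)\,ds .
$$

By stationarity, Jensen's inequality and Proposition 2.2 a), the right hand side has a bounded exponential moment. A union bound over $j$ and $i$ gives

$$
\mu_N(\mathcal G^c)\le C\ell^2e^{-c\Lambda}=O(\ell^{-\infty}).
$$

Let $\delta_j(s)=|r_j(s)-r_j^\ell(s)|+|p_j(s)-p_j^\ell(s)|$, where the superscript refers here to the partial dynamics centred at $0$. On $\mathcal G$ the forces are bounded by $C\Lambda^{d-1}$. So, for large $t$, all coordinates with $|j|\le\ell$ and all $\delta_j$ with $|j|\le\ell$ stay below $\ell^2$.

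For $|j|<\ell$ the two systems of equations coincide. On $\mathcal G$ we therefore have, for $0\le s\le2t$,

$$
\delta_j(s)\le K\int_0^s\max_{|i-j|\le m}\delta_i(s')\,ds',\qquad K=C\Lambda^{d-2},
$$

and likewise for negative times. Iterate this $n=\lfloor\ell/(2m)\rfloor$ times. For $|j|\le\ell/2$ we obtain

$$
\delta_j(s)\le\ell^2\,\frac{(2Kt)^n}{n!}\le\ell^2\Big(\frac{2eKt}n\Big)^n\le\ell^2e^{-n}.
$$

The last step holds because $\ell\ge t(\log t)^{2d}$ implies $n\ge2e^2Kt$ for $t\ge t_0$.

Since $\nabla f$ grows polynomially, $|f_0(t')-f_0^\ell(t')|\le\ell^{C}e^{-n}$ on $\mathcal G$. Both dynamics preserve $\mu_N$, so the contribution of $\mathcal G^c$ to the $L^4$ norm is at most $2\|f\|_8\,\mu_N(\mathcal G^c)^{1/8}=O(\ell^{-\infty})$. ∎
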